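\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The $\Phi^4_3$ Limit of the Canonical Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a Bose gas with a fixed number of particles on the three-dimensional torus, in the critical window of Bose-Einstein condensation and with an interaction of shrinking range. We prove that all its reduced density matrices converge to the moments of the complex $\Phi^4_3$ measure conditioned on its renormalized mass. This holds for every value of the mass. The main step is a local limit theorem for the mass, uniform in the range of the interaction. It shows in particular that the mass has a smooth and strictly positive density under $\Phi^4_3$.
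\end{abstract}

\section{Introduction}

Let $N$ bosons move on $\T=(\R/2\pi\mathbb Z)^3$ at inverse temperature $\lambda$. Their equilibrium state on $L^2_{\rm sym}(\T^N)$ is
\begin{equation}\label{state}
\Gamma_N=\frac{e^{-\lambda H_N}}{\Tr e^{-\lambda H_N}},\qquad
H_N=-\sum_{j=1}^N\Delta_j+\lambda\sum_{j<l}v_\ve(x_j-x_l),
\end{equation}
where $v_\ve$ is an approximate delta function of range $\ve$. As $\lambda\searrow0$, the ideal gas starts to condense when $N$ is within $O(1/\lambda)$ of
\[
\bar N_\lambda=\sum_{k\in\mathbb Z^3}\frac1{e^{\lambda(1+|k|^2)}-1}.
\]
In this window the long waves of the interacting gas should be described by the complex $\Phi^4_3$ measure $\nu$, whose formal density is $\exp(-\int(|\nabla\phi|^2+|\phi|^2+\frac12|\phi|^4))$. Nam, Zhu and Zhu \cite{nzz} proved this in the grand canonical ensemble, where $N$ is random and the chemical potential contains divergent counterterms.

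For fixed $N$, Dinh and Rougerie \cite{dr} derived a Hartree measure conditioned on its $L^2$-mass in dimension one. They left open the case of higher dimensions, where the mass is infinite and one has to condition on a renormalized mass. We solve this problem in dimension three for the local field theory. We construct the measure $\nu_m$ obtained by conditioning $\nu$ on $\int\wick{|\phi|^2}=m$, for every $m\in\R$. We then show that
\[
\lambda^k\Tr[\Gamma_N\,a^*(f)^ka(f)^k]\to\int|\la f,\phi\ra|^{2k}\,\nu_m(d\phi)
\quad\text{if}\quad \lambda(N-\bar N_\lambda)\to m+\frac\pi4 ,
\]
for all $k$, with $\ve$ allowed to vanish like a small power of $\lambda$ (Theorem \ref{thm.main}).

There are three natural ways to condition on the mass.
\begin{enumerate}
\item[{\bf (a)}] Disintegrate $\nu$ with respect to the mass $M$.
\item[{\bf (b)}] Condition the Gaussian free field first and then insert the interaction as a density, as in \cite{oq,dr}.
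\item[{\bf (c)}] Give a meaning to the delta function $\delta_m(M)=\frac1{2\pi}\int e^{i\xi(M-m)}d\xi$ directly under the interacting measure.
\end{enumerate}
Method {\bf (a)} gives only almost every $m$, and it says nothing about a single value of $N$. Method {\bf (b)} needs a density, whereas $\Phi^4_3$ is singular with respect to the free field (see \cite{bg} for the real field). We therefore use {\bf (c)}. The difficulty is to prove decay of the characteristic function of $M$ uniformly in $\ve$. We do this by treating $i\xi$ as an imaginary chemical potential in a truncated renormalization group expansion.

The paper is arranged as follows. Section \ref{sec.pre} collects standard facts. In Section \ref{sec.eff} we integrate out the short scales when the field is not too large, and in Section \ref{sec.large} we show that large fields are unlikely. The measures $\nu_m$ are constructed in Section \ref{sec.cond}. The theorem on the Bose gas is stated in Section \ref{sec.main} and proved in Section \ref{sec.proof}.

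\medskip\noindent{\bf Notation}\\
We fix an even $v\in C_c^\infty(\R^3)$ with
\[
v\ge0,\qquad \hat v\ge0,\qquad \textstyle\int v=1.
\]
In particular $v(0)>0$. We take $\ve$ so small that $v_\ve=\ve^{-3}v(\cdot/\ve)$ is a function on $\T$. Constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, do not depend on $\ve$, $\lambda$ or the scales $t,K,L$ unless we say so.
\begin{itemize}
\item We write $\hat f(k)=\la e_k,f\ra$ with $e_k=(2\pi)^{-3/2}e^{ik\cdot x}$, and $\la k\ra^2=1+|k|^2$. We set
\[
\|f\|_v^2=\la f,v_\ve*f\ra=\sum_k\hat v(\ve k)|\hat f(k)|^2\le\|f\|_2^2.
\]
\item A translation invariant operator $B$ has kernel $B(x-y)$ and symbol $B[k]$. We use $h=1-\Delta$, $G=h^{-1}$, $P_t=e^{-h/t^2}$ and $G_t=P_tG$.
\item For $t\ge1$ we put $\ell_t=1+\log t$ and $|f|_t=\|f\|_\infty+t^{-1}\|\nabla f\|_\infty$.
\item The gradient $F'$ of a real functional is defined by $DF(\phi)g=2\re\la g,F'(\phi)\ra$.
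\item A quantity depending on $K$ is \emph{negligible} if it is $O(K^{-\kappa})$ for every $\kappa$.
\end{itemize}

\section{Preliminaries from Gaussian analysis and quantum statistical mechanics}\label{sec.pre}

Everything in this section is standard. We use Wick's theorem, Gaussian hypercontractivity and Gaussian concentration freely (see \cite{bo,ja}).

\subsection{Review of the free field}

We have $0<G(x)=(4\pi|x|)^{-1}+O(1)$. For $t\ge1$ and a multi-index $I$,
\begin{equation}\label{kernels}
|\partial^IG_t(x)|\lesssim t^{|I|}(|x|+t^{-1})^{-1},\qquad \|\partial^IP_t(\cdot)\|_1\lesssim t^{|I|},\qquad \dot G_t=2t^{-3}P_t .
\end{equation}
For $q>3$, Sobolev's inequality gives
\begin{equation}\label{sob}
|f|_t\lesssim t^{3/q}\sum_{|I|\le2}t^{-|I|}\|\partial^If\|_q .
\end{equation}

Under $\PP$, let $(\phi_t)_{t>0}$ be the continuous complex Gaussian martingale with $\E[\phi_t(x)\bar\phi_t(y)]=G_t(x-y)$ and $\E[\phi_t(x)\phi_t(y)]=0$. Its filtration is $(\cF_t)$. Each $\phi_t$ is smooth, and $\phi=\phi_\infty$ is the free field. Doob's inequality on dyadic intervals and \eqref{sob} show that
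\begin{equation}\label{G1}
\sup_{t\ge1}t^{-0.51}|\phi_t|_t\quad\text{has moments of all orders.}
\end{equation}
For $K\le\infty$, a computation of covariances shows that
\begin{equation}\label{G2}
(\phi_t-P_tP_K^{-1}\phi_K)_{t\le K}\quad\text{is independent of }(\phi_s)_{s\ge K}.
\end{equation}
Again for $K\le\infty$, the Cameron-Martin formula reads
\begin{equation}\label{CM}
\E\bigl[F(\phi_K-g)\exp\bigl(2\re\la G_K^{-1}g,\phi_K\ra-\la g,G_K^{-1}g\ra\bigr)\bigr]=\E[F(\phi_K)].
\end{equation}
We write $\wick{J}_t$ for the Wick ordering of a polynomial $J$ with respect to $G_t$. The process $\wick{J}_t(\phi_t)$ is a martingale. Finally, $\sigma=\wick{|\phi|^2}$ and $M=\int_\T\sigma$.

\subsection{Review of the ideal Bose gas}\label{sub.ideal}

On the bosonic Fock space over $L^2(\T)$, with creation and annihilation operators $a^*,a$, let $\mathbb H=\lambda\,d\Gamma(h)$ and $\Gamma^0=e^{-\mathbb H}/\Tr e^{-\mathbb H}$. Define a smooth field $\psi$ by
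\[
\hat\psi(k)=b_k\hat\phi(k),\qquad b_k=\bigl(\lambda\la k\ra^2/(e^{\lambda\la k\ra^2}-1)\bigr)^{1/2}.
\]
The Glauber-Sudarshan formula says that $\Gamma^0$ is the expectation of the projection onto the coherent vector of $\psi/\sqrt\lambda$. In that vector the particle positions form a Poisson process of intensity $|\psi|^2/\lambda$. We enlarge the probability space so that, given $\phi$, the points $x_1,\dots,x_{\cN}$ form this process. Since $\Gamma^0$ commutes with the particle number, $\Gamma^0=\E[\Pi]$, where $\Pi$ projects onto $(\psi/\|\psi\|_2)^{\otimes\cN}$.

We need two properties of the quantum relative entropy $\mathcal H$ (see \cite{op}). The first is Pinsker's inequality $\|\Gamma-\Gamma'\|_1^2\le2\mathcal H(\Gamma|\Gamma')$. The second is monotonicity, in the form
\begin{equation}\label{mono}
\mathcal H(\E[D\Pi]\,|\,\E[\Pi])\le\E[D\log D]\qquad\text{if }D\ge0,\ \E[D]=1.
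\end{equation}

\section{Effective potentials of Hartree measures}\label{sec.eff}

\subsection{The Hartree measures}

Put $a_\ve=\int v_\ve(z)G(z)dz$ and
\[
R\phi(x)=\int v_\ve(z)G(z)(\phi(x+z)-\phi(x))\,dz,\qquad\text{so that}\quad |R[k]|\lesssim\min(\ve|k|^2,\ve^{-1}).
\]
Let
\[
V_1=\frac12\iint v_\ve(x-y)\,\wick{|\phi(x)|^2|\phi(y)|^2}\,dxdy+\wick{\la\phi,R\phi\ra}.
\]
By Wick's theorem, the second chaos component of $V_1^2/2$ is $\wick{\la\phi,\Sigma\phi\ra}$, where
\begin{equation}\label{Sigma}
\Sigma=S+S'+RGR .
\end{equation}
Here $S'(x)=(GRG)(0)\delta(x)+v_\ve(x)(GRG)(x)$ and
\[
S(x)=\iint v_\ve(z)v_\ve(z')G(x+z+z')\bigl\{G(x)G(x+z+z')+G(x+z)G(x+z')\bigr\}dzdz'.
\]
Since $\sum_k|R[k]|\la k\ra^{-4}\lesssim1$, the measure $S'$ has bounded total variation. The bounds $G(x)\lesssim|x|^{-1}$ and $v_\ve\lesssim\ve^{-3}$ give
\begin{equation}\label{sunset}
0\le S(x)\lesssim|x|^{-3}\ \text{ for }|x|\ge C\ve,\qquad\int_{|x|\le C\ve}S(x)dx\lesssim1 .
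\end{equation}
We set $\beta_\ve=\Sigma[0]=O(\log(1/\ve))$, $\theta_\ve=a_\ve-\beta_\ve$ and
\[
V=\tfrac12\|\sigma-\theta_\ve\|_v^2=V_1+\beta_\ve M+\text{const},\qquad Z=\E[e^{-V}],\qquad \PP_\ve=Z^{-1}e^{-V}\PP .
\]
The law $\nu^\ve$ of $\phi$ under $\PP_\ve$ is the renormalized Hartree measure. By Jensen's inequality,
\begin{equation}\label{nelson}
V\ge0,\qquad Z\ge e^{-\E[V]}\ge e^{-C/\ve^2}.
\end{equation}
As $V$ depends only on $\phi_\infty$, the process in \eqref{G2} has the same law under $\PP_\ve$ as under $\PP$.

\subsection{Expansion of the effective potential}

A \emph{form} of degree $d$ is a finite sum of functionals
\[
\phi\mapsto\int_\T dx\int_{\T^d}\rho(dz)\prod_{l=1}^d\Phi_l(x+z_l).
\]
Here $\rho$ is a finite complex measure, and each $\Phi_l$ is $\phi$, $\bar\phi$ or a first derivative of one of them. A summand with $s$ derivatives costs $t^s|\rho|(\T^d)$. For a form $J$, let $\|J\|_t$ be the infimum of the total cost over all representations. It is non-decreasing in $t$. Constants are forms of degree $0$, normed by their absolute value. We set
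\[
w_t(J)=t^{d/2-3}\|J\|_t,\qquad \gamma=1+t^{-1/2}|\phi|_t .
\]

\begin{lemma}\label{lem.forms}
Let $J,\tilde J$ be real forms of degrees $d,\tilde d\ge2$, let $t\ge1$ and let $F=\wick{J}_t$. Then
\begin{gather*}
|F(\phi)|\lesssim t^3w_t(J)\gamma^d,\qquad |P_tF'(\phi)|_t\lesssim t^{5/2}w_t(J)\gamma^{d-1},\\
|D^2F(\phi)(g,g)|\lesssim t^2w_t(J)\gamma^{d-2}(\|g\|_2^2+t^{-2}\|\nabla g\|_2^2).
\end{gather*}
The $t$-derivative of the bracket of $\wick{J}_t(\phi_t)$ and $\wick{\tilde J}_t(\phi_t)$ is a sum of Wick ordered forms of degrees $d+\tilde d-2l$, $l\ge1$, each with $w_t\lesssim t^{-1}w_t(J)w_t(\tilde J)$.
\end{lemma}

\begin{proof}
By \eqref{kernels}, contracting two factors with $G_t$ multiplies the norm by at most $Ct$ and lowers the degree by two. So $F$ is a sum of forms of degree at most $d$ with $w_t\lesssim w_t(J)$. The three bounds follow from H\"older's inequality and \eqref{kernels}. A term of the bracket joins $J$ to $\tilde J$ by one kernel $\dot G_t$ and $l-1$ kernels $G_t$. We bound the first in $L^1$ and the others in $L^\infty$. The resulting norm is $O(t^{l-4}\|J\|_t\|\tilde J\|_t)$, as claimed.
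\end{proof}

Let $B$ be the identity or $B_L=1-P_L^2$ with $L\ge1$, and put $M_B=\wick{\la\phi,B\phi\ra}$. We define
\[
X^{1,0}_t=\E[V-\beta_\ve M|\cF_t],\qquad X_t^{0,1}=-\E[M_B|\cF_t].
\]
For $\mathbf a=(r,j)$ with $|\mathbf a|=r+j\ge2$ we define recursively
\begin{equation}\label{rec}
X_t^{\mathbf a}=\mathbf 1_{\mathbf a=(2,0)}\beta_\ve\E[M|\cF_t]-\frac12\sum_{\mathbf b+\mathbf c=\mathbf a}\E\bigl[\la X^{\mathbf b},X^{\mathbf c}\ra_\infty-\la X^{\mathbf b},X^{\mathbf c}\ra_t\,\big|\,\cF_t\bigr],
\end{equation}
where $\mathbf b,\mathbf c\ne0$. For fixed $\ve$, induction and the Burkholder-Davis-Gundy inequality show that these are continuous semimartingales whose martingale parts and total variations have all moments. The sum in \eqref{rec} tends to $0$ almost surely as $t\to\infty$.

\begin{proposition}\label{prop.kernels}
For $t\ge1$ we have $X_t^{r,j}=\sum_d\wick{J^{r,j}_{d,t}}_t(\phi_t)$, with forms of even degrees $d\le2r+2$ which have the following properties.
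\begin{enumerate}
\item[{\rm (1)}] Unless $d=j=0$, we have $w_t(J^{r,j}_{d,t})\lesssim t^{-r-2j}\ell_t^{\lfloor r/2\rfloor}$.
\item[{\rm (2)}] If $B=B_L$ and $j\ge1$, this bound also holds with an extra factor $(t/L)^{1/2}$, except for the constant $J^{1,1}_{0,t}=\Tr[RB(G^2-G_t^2)]$.
\item[{\rm (3)}] For $d\ge2$, the kernel of $J^{r,0}_{d,t}$ converges as a distribution when $\ve\searrow0$. The limit does not depend on $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will use
\begin{equation}\label{taylor}
\phi(x+z)-\phi(x)=\int_0^1z\cdot\nabla\phi(x+uz)du .
\end{equation}
It gives $\|\la\phi,R\phi\ra\|_t\lesssim t$ and $\|\la\phi,B_L\phi\ra\|_t\lesssim\min(1,t/L)$. The quartic part of $V_1$ has bounded norm. Also $v_\ve\to\delta$ and $R\to0$ as distributions. This proves the case $r+j=1$.

Let $r+j\ge2$. Constants do not contribute to brackets, and conditional expectation only changes the scale of the Wick ordering. So the sum in \eqref{rec} contributes $\int_t^\infty J_sds$ in degree $d$. By induction and Lemma \ref{lem.forms},
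\[
\|J_s\|_t\le\|J_s\|_s\lesssim s^{2-d/2-r-2j}\ell_s^{\lfloor r/2\rfloor}.
\]
If $B=B_L$ and $j\ge1$, one of the two factors of each bracket supplies $(s/L)^{1/2}$. When $d/2+r+2j\ge4$, integration gives (1) and (2). Dominated convergence gives (3), because contraction with smooth kernels preserves convergence of distributions.

Apart from constants with $j=0$, two terms remain. The first is the constant term of $X^{1,1}_t={\rm Cov}(V_1,M_B|\cF_t)$. It equals the trace in (2), which is bounded.

The second is the quadratic term of $X_t^{2,0}=\beta_\ve\E[M|\cF_t]-\frac12{\rm Var}(V_1|\cF_t)$. Its operator is $\Sigma[0]-\Sigma+\Sigma_t$, where $\Sigma_t=S_t+S_t'+RG_tR$ is \eqref{Sigma} with $G_t$ in place of $G$ and with the same $R$. The measures $S'$ and $S'_t$ have bounded variation. The form $\la R\phi,(G-G_t)R\phi\ra$ has norm $O(t\cdot t^{-2}\cdot t)$. H\"older's inequality gives $\int S_t\le2\int G_t(x)^3dx\lesssim\ell_t$. By \eqref{taylor} and \eqref{sunset}, the form of $S-S[0]$ has norm at most
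\[
C\int S(z)\min(t|z|,1)dz\lesssim\ell_t .
\]
This proves (1). As $\ve\searrow0$ we have $\Sigma_t(x)\to2G_t(x)^3$ as distributions and
\[
\Sigma[k]-\Sigma[0]\to2\int G(z)^3(\cos(k\cdot z)-1)dz ,
\]
with the left side bounded by $C\la k\ra^2$. This proves (3).
\end{proof}

From now on $\alpha=0.74$. Given an integer $\kappa\ge1$, put $n=2\kappa+8$ and
\[
X_t^\xi=\sum_{1\le r+j\le n}(i\xi)^jX_t^{r,j},\qquad X_t=X_t^0 .
\]
Then $X^\xi_\infty=V-i\xi M_B$. Let $H_t^\xi dt$ be the sum of the terms of $\frac12d\la X^\xi,X^\xi\ra_t$ with $|\mathbf b|+|\mathbf c|>n$. By \eqref{rec} and It\^o's formula, $\exp(-X_t^\xi-\int^tH_s^\xi ds)$ is a local martingale.

We regard these processes as functions of the field. Suppose that $|\phi|_t\le3t^\alpha$ and $|\xi|\le t$. Then $\gamma^2\lesssim t^{0.48}$, so Lemma \ref{lem.forms} and Proposition \ref{prop.kernels} give
\begin{gather}
|X_t^{r,j}|\lesssim t^{3.48-0.51r-2j}\quad(j\ge1),\qquad |H_t^\xi|\lesssim t^{-\kappa-1},\label{size}\\
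|P_tX_t'|_t\lesssim t^{3/2}\gamma^3,\qquad \|P_tX_t'-P_t((v_\ve*|\phi|^2)\phi)\|_\infty\lesssim t^{1+\alpha},\label{force}\\
|D^2X_t(g,g)|\lesssim t^{2\alpha}(\|g\|_2^2+t^{-2}\|\nabla g\|_2^2).\label{hess}
\end{gather}
When $B$ is the identity, put $m_t=-\sum_{r<n}X_t^{r,1}$ and $s_t^2=-2X_t^{0,2}={\rm Var}(M|\cF_t)$. We have $s_t^2\ge\Tr(G-G_t)^2\ge c/t$. So \eqref{size} yields, for large $t$,
\begin{equation}\label{gauss}
X_t^\xi-X_t=-i\xi m_t+\tfrac12\xi^2s_t^2\,(1+O(t^{-0.03})),\qquad c/t\le s_t^2\le1 .
\end{equation}

\subsection{Integration over small fields}

Let $\tau_K=\inf\{t\ge K:|\phi_t|_t\ge3t^\alpha\}$ and $D_K=\{\tau_K=\infty\}$.

\begin{lemma}\label{lem.small}
Let $K$ be large, depending on $\kappa$. Let $|\xi|\le K$ if $B$ is the identity, and $|\xi|\le K^{1/4}$ otherwise. On $\{|\phi_K|_K\le2K^\alpha\}$,
\begin{equation}\label{small1}
\E[e^{-V+i\xi M_B}\mathbf 1_{D_K}|\cF_K]=e^{-X_K^\xi}+O(K^{-\kappa})e^{-X_K}.
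\end{equation}
On $\{|\phi_K|_K\le K^\alpha\}$, for every $T\ge K$,
\begin{equation}\label{small2}
\E[e^{-V}\mathbf 1_{D_K}\mathbf 1_{\{|\phi_T|_T>2T^\alpha\}}|\cF_K]\lesssim T^{-\kappa}e^{-X_K}.
\end{equation}
\end{lemma}

\begin{proof}
We work conditionally on $\cF_K$, write $\tau=\tau_K$ and set
\[
\mathcal E_t^\xi=\exp\Bigl(X_K-X^\xi_{t\wedge\tau}-\int_K^{t\wedge\tau}H_s^\xi ds\Bigr).
\]
This process is bounded on bounded intervals, so it is a martingale. By Girsanov's theorem, under $\QQ_T=\mathcal E_T^0\PP$ we have for $K\le t\le T$
\[
\phi_t=\phi_K+W_t+Y_t,\qquad Y_t=-\int_K^{t\wedge\tau}2s^{-3}P_sX_s'\,ds ,
\]
where $W$ has the $\PP$-law of $\phi_\cdot-\phi_K$. By \eqref{force}, $|Y_t|_t\lesssim t^{0.22}$.

We first show that $\mathcal E^0$ is uniformly integrable. In this paragraph constants may depend on $\ve$ and $K$, and $\Xi$ denotes random variables whose $\QQ_T$-moments of every order are bounded in $T$. By \eqref{G1}, $|\phi_t|_t\le\Xi t^{0.51}$. Inserting this in \eqref{force} and interpolating gives
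\[
\|Y_t\|_{C^{1/4}}\le\Xi\int_K^\infty s^{1/4-3+1.53}ds .
\]
For $r\ge2$, Lemma \ref{lem.forms} gives $d\la X^{r,0}\ra_t/dt\le\Xi t^{-3/2}$. For $r=1$, put $\sigma_t=|\phi_t|^2-G_t(0)$. Then
\[
(X_t^{1,0})'=(v_\ve*\sigma_t)\phi_t+(v_\ve\cdot(G-G_t))*\phi_t-a_\ve\phi_t .
\]
Expand $\sigma_t$ in $W_t$ and $\phi_K+Y_t$. After convolution with $v_\ve$, the Wick square of $W_t$ and the function $|\phi_K+Y_t|^2-G_K(0)$ have $L^2(\T)$-norms with bounded moments. The cross term is at most $C\|W_t\|_{H^{-1/5}}\|\phi_K+Y_t\|_{C^{1/4}}$, which is $O(t^{0.3})$ in every $L^q(\QQ_T)$. Hence $d\la X^{1,0}\ra_t/dt$ has expectation $O(t^{-3+1.62})$. It follows that
\[
\E[\mathcal E_T^0\log\mathcal E_T^0]=\tfrac12\E_{\QQ_T}[\la X\ra_{T\wedge\tau}-\la X\ra_K]
\]
is bounded in $T$, which gives uniform integrability.

Thus $\QQ=\mathcal E^0_\infty\PP$ is a probability measure. We now return to uniform constants. If $\tau<\infty$, then $|W_\tau|_\tau\ge\tau^{0.6}$. So $\QQ(D_K^c)$ is negligible by \eqref{G1}. On $D_K$, \eqref{size} gives
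\[
\mathcal E^\xi_\infty=e^{X_K-V+i\xi M_B}(1+O(K^{-\kappa})).
\]
Up to time $\tau$ we have $\re(X_t^\xi-X_t)\ge-C$. This follows from \eqref{gauss} if $B$ is the identity and from \eqref{size} otherwise. Therefore $|\mathcal E_t^\xi|\lesssim\mathcal E_t^0$, and so $\E[\mathcal E_\infty^\xi]=\mathcal E_K^\xi$. This proves \eqref{small1}. Finally, the event in \eqref{small2} forces $|W_T|_T\ge T^{0.6}$, which has $\QQ$-probability $O(T^{-\kappa})$.
\end{proof}

\begin{remark}
The recursion \eqref{rec} is the perturbative solution of Polchinski's equation \cite{po}, in the martingale form of \cite{lrv,fgr}. Truncated flows are used in \cite{dgr,gm}, and $\QQ$ is related to the drift measure of \cite{bg}. Separating small and large fields is classical \cite{be}. The maximum principle, which we use next, was applied to the dynamical model in \cite{mw}.
\end{remark}

\section{Uniform estimate of large fields}\label{sec.large}

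Let $\cS_K=\{|\phi_t|_t\le t^\alpha\text{ for all }t\ge K\}$.

\begin{theorem}\label{thm.large}
$\PP_\ve(\cS_K^c)$ is negligible, uniformly in $\ve$.
\end{theorem}

\begin{proof}
Put $A=K^\alpha$. It suffices to prove that
\begin{equation}\label{goal}
\PP_\ve(\cS_K\cap\{|\phi_K|_K>A/8\})\quad\text{is negligible.}
\end{equation}
Indeed, by \eqref{G1} and \eqref{G2}, outside an event of negligible probability we have $|\phi_t|_t\le2|\phi_K|_K+K^{0.6}$ for $K/2\le t\le K$. So \eqref{goal} makes $\PP_\ve(\cS_K\setminus\cS_{K/2})$ negligible. Almost surely $\cS_K$ holds for large $K$, because $\PP_\ve\ll\PP$. Summing over the scales $2^lK$ then proves the theorem.

Below, $x\in\T$, $|I|\le2$ and $u\in\{\pm1,\pm i\}$ are arbitrary.

\medskip\noindent{\it Case 1: $\ve\ge K^{-0.35}$.} By \eqref{nelson}, $\PP_\ve\le e^{CK^{0.7}}\PP$, and $\PP_\ve(V>K^{0.71})$ is negligible. Let
\[
f=uK^{-1/2-|I|}\partial^IP_K(\cdot-x),\qquad g=Gf .
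\]
By \eqref{kernels}, $\la f,g\ra\lesssim1$, $\|g\|_3\lesssim K^{-1/2}\ell_K$ and $\|g\|_4^2\lesssim K^{-1/2}$. The seminorm $\phi\mapsto\|\bar g\phi\|_v$ has second moment at most $a_\ve\|g\|_2^2\lesssim K^{-0.65}$. Its Lipschitz constant along $H^1\subset L^6$ is $O(\|g\|_3)$. Gaussian concentration gives
\[
\PP(\|\bar g\phi\|_v>K^{-0.13})\le\exp(-cK^{0.74}/\ell_K^2),
\]
so this event has negligible $\PP_\ve$-probability too.

The shift $\phi\mapsto\phi-g$ adds $|g|^2-2\re(\bar g\phi)$ to $\sigma$. Outside the two events above, it therefore increases $V$ by $O(K^{0.355-0.13})=O(K^{0.225})$. Apply \eqref{CM} to $\phi$ with $F=e^{-V}$. By Markov's inequality, $\PP_\ve(\re\la f,\phi\ra>K^{0.23})$ is negligible. We also have the crude bounds $\E_\ve|\la f,\phi\ra|^q\lesssim K^q$ for all $q$, from $\PP_\ve\le e^{CK^{0.7}}\PP$. Together these give, for every $q$,
\[
\E_\ve|K^{-|I|}\partial^IP_K\phi(x)|^q\lesssim K^{0.73q}.
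\]
By \eqref{sob}, $\PP_\ve(|P_K\phi|_K>K^{0.735})$ is negligible. Now \eqref{goal} follows from \eqref{G1} and \eqref{G2}.

\medskip\noindent{\it Case 2: $\ve<K^{-0.35}$.} Here we write $\phi$ for $\phi_K$ and take $\kappa=1$. By \eqref{small1}, for $F\ge0$,
\begin{equation}\label{sandwich}
\E_\ve[F(\phi)\mathbf 1_{\cS_K}]\le\frac2Z\E[Fe^{-X_K};|\phi|_K\le A],\qquad \E[e^{-X_K};|\phi|_K\le2A]\le2Z .
\end{equation}
We first show that $\phi$ nearly solves the classical field equation. Set
\[
\zeta=(h+K)^{-1}(h\phi+P_KX_K'),\qquad g=uK^{-1/2-|I|}\partial^I\bigl(P_K(h+K)^{-1}\bigr)(\cdot-x).
\]
Summing the Fourier series gives
\[
\la g,G_K^{-1}g\ra\lesssim1,\qquad |g|_K\lesssim K^{1/2},\qquad \|g\|_2^2+K^{-2}\|\nabla g\|_2^2\lesssim K^{-3/2}.
\]
If $|\phi|_K\le A$, then \eqref{hess} gives $X_K(\phi-g)\le X_K(\phi)-2\re\la g,X_K'\ra+C$. Apply \eqref{CM} with $F=e^{-X_K}\mathbf 1_{\{|\phi|_K\le2A\}}$ and use \eqref{sandwich}. We obtain
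\[
\E_\ve\bigl[\exp\bigl(2K^{-1/2-|I|}\re(u\,\partial^I\zeta(x))\bigr)\mathbf 1_{\cS_K}\bigr]\lesssim1 .
\]
By \eqref{sob}, $\PP_\ve(\cS_K\cap\{|\zeta|_K>K^{0.6}\})$ is negligible.

It remains to show that, for large $K$, the bounds $|\zeta|_K\le K^{0.6}$ and $A/8<|\phi|_K\le A$ cannot both hold. Suppose they do. Put $Y=\phi-\zeta$ and $U=v_\ve*|\phi|^2\ge0$. By \eqref{force},
\[
\Delta Y=Y+P_KX_K'-K\zeta=P_K(U\phi)+O(KA).
\]
Thus $\|Y\|_\infty\le2A$ and $\|\Delta Y\|_\infty\lesssim A^3$, whence $\|\nabla Y\|_\infty\lesssim A^2=o(KA)$. It follows that $y:=\|Y\|_\infty\ge A/9$.

Let $|Y(x)|>y/2$ and $e=Y(x)/|Y(x)|$. Then $\re(\bar e\phi)\ge y/4$ within distance $c/A$ of $x$. The kernel of $P_K$ is positive, and its mass beyond that distance is negligible. Consequently
\begin{equation}\label{kato}
\Delta|Y|\ge\re(\bar e\Delta Y)\ge\tfrac y4P_KU-CKA\qquad\text{on }\{|Y|>y/2\}.
\end{equation}
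At a maximum point $x_0$ of $|Y|$ this gives $P_KU(x_0)\lesssim K$.

On the other hand, \eqref{kato} implies $\Delta(|Y|-y/2)_+\ge-CKA$ as distributions. By the mean value inequality, the average of $|Y|$ over the ball of radius $r\le cK^{-1/2}$ about $x_0$ is at least $y/4$. The average of $|\phi|^2$ is then at least $cA^2$. Let $l=\max(\ve,1/K)\le K^{-0.35}$. Since $v(0)>0$, we have $P_Kv_\ve\ge cl^{-3}$ within distance $cl$ of the origin. Taking $r=c\min(l,K^{-1/2})$, we find
\[
P_KU(x_0)\ge cA^2(r/l)^3\ge cK^{1.48-0.45}=cK^{1.03}.
\]
This is a contradiction for large $K$.
\end{proof}

Apply the theorem and \eqref{G2} at a scale $t\ge\la k\ra$. We see that $\PP_\ve(|\hat\phi(k)|>Ct)=O(t^{-\kappa})$ for all $\kappa$. Hence, using \eqref{G2} once more for the second bound,
\begin{equation}\label{moments}
\|\hat\phi(k)\|_{L^q(\PP_\ve)}\lesssim\la k\ra,\qquad \|\hat\phi(k)-\hat\phi_K(k)\|_{L^q(\PP_\ve)}\lesssim\la k\ra^3/K\qquad(q<\infty).
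\end{equation}

\section{Conditioning the $\Phi^4_3$ measure}\label{sec.cond}

Let $\mathcal P$ be the class of $C^1$-functions of finitely many Fourier coefficients whose gradients grow at most polynomially. Let $M^{(L)}=\|P_L\phi\|_2^2-\Tr(P_L^2G)$. This is a continuous function on $H^{-4}(\T)$.

\begin{theorem}\label{thm.cond}
{\rm (1)} As $\ve\searrow0$, $\nu^\ve$ converges weakly on $H^{-4}(\T)$ to a probability measure $\nu$ which does not depend on $v$.\\
{\rm (2)} As $L\to\infty$, $M^{(L)}$ converges in $\nu$-probability to a random variable $\mathsf M$. The law of $(\phi,M)$ under $\nu^\ve$ converges to that of $(\phi,\mathsf M+\pi/4)$ under $\nu$.\\
{\rm (3)} For $F\in\mathcal P$, the images of $F\nu^\ve$ under $M$ and of $F\nu$ under $\mathsf M$ have continuous densities $p_\ve^F$ and $p^F$. Moreover, $p^F_\ve(\cdot+\pi/4)\to p^F$ uniformly.\\
{\rm (4)} The density $p=p^1$ is smooth, and $p(m)>0$ for every $m\in\R$.
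\end{theorem}

\begin{proof}
Put $\Omega_K=D_K\cap\{|\phi_K|_K\le K^\alpha\}$. It contains $\cS_K$, so $\PP_\ve(\Omega_K^c)$ is negligible.

(1) Tightness follows from \eqref{moments}. By \eqref{small1}, the $\PP_\ve$-law of $\phi_K$ is within $O(1/K)$ in total variation of its law under the normalization of $e^{-X_K}\mathbf 1_{\{|\phi_K|_K\le K^\alpha\}}\PP$. The constant term of $X_K$ cancels in this normalization. By Proposition \ref{prop.kernels} and bounded convergence, the latter law has a limit independent of $v$. Letting $K\to\infty$ and using \eqref{moments}, we get convergence of the joint laws of the Fourier coefficients.

(2) Take $B=B_L$, so that $M_B=M-M^{(L)}$. Let $\xi$ range over a bounded set. By \eqref{small1} and Proposition \ref{prop.kernels} (2),
\[
\bigl|\E_\ve[e^{i\xi M_B}]-\exp\bigl(-i\xi\Tr[RB_L(G^2-G_K^2)]\bigr)\bigr|\le C/K+C_KL^{-1/2}.
\]
For fixed $K$ and $L$, the trace differs from $\Tr[RG^2]$ by $O(\ve)$. The kernel of the operator $G^2$ satisfies $G^2(z)-G^2(0)=-|z|/(8\pi)+O(|z|^2)$. Therefore
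\[
\Tr[RG^2]=(2\pi)^3\int v_\ve(z)G(z)\bigl(G^2(z)-G^2(0)\bigr)dz\to-\frac{(2\pi)^3}{32\pi^2}=-\frac\pi4 .
\]
Let $\ve\searrow0$, then $L\to\infty$, then $K\to\infty$. For every $\delta>0$ we obtain
\[
\lim_{L\to\infty}\limsup_{\ve\searrow0}\nu^\ve(|M-M^{(L)}-\pi/4|>\delta)=0 .
\]
Together with (1), this shows that $M^{(L)}$ is Cauchy in $\nu$-probability, and it gives the joint convergence.

(3) From now on $B$ is the identity. By \eqref{small1} and \eqref{gauss}, if $|\xi|\le K$ and $|\phi_K|_K\le2K^\alpha$, then
\begin{equation}\label{decay}
\bigl|\E[e^{-V+i\xi M}\mathbf 1_{D_K}|\cF_K]\bigr|\lesssim(e^{-c\xi^2/K}+K^{-\kappa})\,\E[e^{-V}\mathbf 1_{D_K}|\cF_K].
\end{equation}
For large $|\xi|$ take $K=|\xi|^{3/2}$. By \eqref{moments}, replacing $F(\phi)$ by $F(\phi_K)\mathbf 1_{\Omega_K}$ costs $O(1/K)$ in $L^1(\PP_\ve)$. The cost is negligible if $F=1$. Thus, for every $\kappa$,
\begin{equation}\label{char}
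|\E_\ve[Fe^{i\xi M}]|\le C_F(1+|\xi|)^{-3/2},\qquad|\E_\ve[e^{i\xi M}]|\le C_\kappa(1+|\xi|)^{-\kappa}.
\end{equation}
These Fourier transforms converge pointwise by (2) and \eqref{moments}. Fourier inversion proves (3) and the smoothness of $p$.

(4) We fix $m$ and bound $p^1_\ve(m)$ from below uniformly in $\ve$. Take $\kappa=3$ and a large $K$. On $\{|\phi_K|_K\le K^\alpha\}$ consider the measure
\[
e^{X_K}\E[e^{-V}\mathbf 1_{D_K}\mathbf 1_{\{M\in\,\cdot\,\}}|\cF_K].
\]
For $|\xi|\le K$ its Fourier transform is given by \eqref{small1} and \eqref{gauss}. For $T=|\xi|>K$, write $D_K=\{\tau_K>T\}\cap D_T$, and use \eqref{decay} at scale $T$ together with \eqref{small2}. This shows that the transform is $O(|\xi|^{-3})$. Since $s_K\le1$ and $Ks_K\to\infty$, the density of the measure at $z$ is
\[
s_K^{-1}\bigl\{(2\pi)^{-1/2}e^{-(z-m_K)^2/2s_K^2}+o(1)\bigr\}\qquad(K\to\infty),
\]
uniformly in $z$, $\phi_K$ and $\ve$. For large $K$ it exceeds $1/10$ whenever $|z-m_K|\le s_K$. As $p^1_\ve$ is continuous,
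\begin{equation}\label{pos}
p_\ve^1(m)\ge\frac1{10Z}\E\bigl[e^{-X_K};\ |\phi_K|_K\le K^\alpha,\ |m_K-m|\le cK^{-1/2}\bigr].
\end{equation}

At a constant field $s$ with $0\le s^2\le2G_K(0)$, Proposition \ref{prop.kernels} gives
\[
m_K=(2\pi)^3(s^2-G_K(0))+O(1).
\]
Since $G_K(0)\ge cK$, we can fix $K$ so that, for every $\ve$, one of these constant fields has $m_K=m$. The function $m_K$ is Lipschitz on bounded sets of $C^1$, uniformly in $\ve$. Hence the event in \eqref{pos} contains a $C^1$-ball of fixed radius, centered in a fixed compact set. The law of $\phi_K$ has full support in $C^1$, so the $\PP$-probability of this ball is bounded below.

Finally, $Z\le2\E[e^{-V}\mathbf 1_{\Omega_K}]\le4\sup e^{-X_K}$, where the supremum is over $\{|\phi|_K\le K^\alpha\}$. The oscillation of $X_K$ on this set is bounded uniformly in $\ve$. So the right side of \eqref{pos} is bounded below, and (4) follows from (3).
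\end{proof}

For every $m\in\R$ and $F\in\mathcal P$ we can now define
\begin{equation}\label{num}
\int F\,d\nu_m=\frac{p^F(m)}{p(m)}=\lim_{\delta\searrow0}\E_\nu\bigl[F\,\big|\,|\mathsf M-m|<\delta\bigr].
\end{equation}
For $F=|\hat\phi(k)|^2$, the constant $C_F$ in \eqref{char} grows polynomially in $k$. The conditioned measures on the right of \eqref{num} are therefore tight in a negative Sobolev space, and $\nu_m$ is a probability measure on distributions. The family $(\nu_m)$ is the unique disintegration of $\nu$ along $\mathsf M$ for which these integrals are continuous in $m$.

\begin{remark}
The limit $\nu$ is the complex $\Phi^4_3$ measure. The proof characterizes it by the renormalized expansion of the local interaction $\frac12\int|\phi|^4$. The convergence of renormalized Hartree measures to $\Phi^4_3$ is due to Nam, Zhu and Zhu \cite{nzz}, who used stochastic quantization. We reproved it in (1) to keep the paper self-contained. The finite part of the counterterm only selects the mass parameter of $\nu$. It plays no role after conditioning, because $p_\ve^F/p_\ve^1$ does not depend on $\theta_\ve$.
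\end{remark}

\section{Classical field limit of the canonical Bose gas}\label{sec.main}

On Fock space, let $\cW$ be multiplication by
\[
\cW=\frac12\Bigl\|\lambda\sum_j\delta_{x_j}-(2\pi)^{-3}\lambda\bar N_\lambda-\theta_\ve\Bigr\|_v^2\ge0 .
\]
On the $N$-particle sector it equals $\lambda^2\sum_{j<l}v_\ve(x_j-x_l)$ plus a constant. So the state $\Gamma_N$ of \eqref{state} is the normalized restriction of $e^{-\mathbb H-\cW}$ to that sector. We set
\[
z_N=\Tr_Ne^{-\mathbb H-\cW}\big/\Tr e^{-\mathbb H},
\]
where $\Tr_N$ is the trace on the sector. The following is our main result.

\begin{theorem}\label{thm.main}
Let $m\in\R$ and $\eta=10^{-3}$. Let $\lambda\searrow0$, and let $\ve$ and $N$ depend on $\lambda$ in such a way that
\[
\lambda^\eta\le\ve\to0,\qquad\lambda(N-\bar N_\lambda)\to m+\frac\pi4 .
\]
{\rm (1)} For every $k\ge1$ and every trigonometric polynomial $f$,
\[
\lambda^k\Tr[\Gamma_N\,a^*(f)^ka(f)^k]\to\int|\la f,\phi\ra|^{2k}\,\nu_m(d\phi).
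\]
{\rm (2)} The particle number in the grand canonical state satisfies the local limit theorem
\[
\frac{z_N}{\lambda\sum_{N'}z_{N'}}\to p(m)>0 .
\]
\end{theorem}

By polarization, (1) gives the convergence of every Fourier matrix element of every rescaled reduced density matrix.

\begin{remark}
No counterterm depending on $\ve$ appears in (1). The shift $\pi/4$ is the mass added by the exchange term $R$ at frequencies of order $1/\ve$. It does not depend on $v$. We have not tried to optimize $\eta$.
\end{remark}

\begin{remark}
In the grand canonical ensemble, renormalized Hartree measures were derived in \cite{lnr,fkss}, the $\Phi^4_2$ measure in \cite{fkss2}, and the $\Phi^4_3$ measure in \cite{nzz}. Liang \cite{li} approaches $\Phi^4_d$ limits through upper symbols. The closest canonical result is the one-dimensional theorem of \cite{dr}. Local limit estimates for the critical ideal gas appear in \cite{vo}. Trial states with Poisson weights, similar to the one below, are used together with Feynman-Kac bounds in \cite{foc}. Cox processes are used for interacting gases in \cite{dnr}.
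\end{remark}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

We work under the assumptions of the theorem, on the probability space of Subsection \ref{sub.ideal}. Inside expectations, $\cW$ is evaluated at the random points $x_j$. Let $\Lambda=\lambda^{-1/20}$, and let $\mathcal G$ be generated by $\hat\phi(k)$, $|k|\le\Lambda$. Put
\[
\tilde V=\tfrac12\|\E[\sigma|\mathcal G]-\theta_\ve\|_v^2,\qquad\Upsilon=\lambda(\cN-\bar N_\lambda)-M .
\]

\subsection{Local limit theorem for the point process}

\begin{lemma}\label{lem.couple}
For small $\lambda$, outside an event $\mathcal B$ with $\PP(\mathcal B)\le\exp(-\lambda^{-3\eta})$,
\[
|\cW-\tilde V|+|V-\tilde V|\le\lambda^{0.003},\qquad|\Upsilon|\le\lambda^{0.12}.
\]
\end{lemma}

\begin{proof}
Multiply each $\hat\phi(l)$ by a number $c_l\in[0,1]$. The resulting change in the $k$th Fourier coefficient of the Wick square has variance at most
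\[
C\sum_l\frac{(1-c_lc_{l+k})^2}{\la l\ra^2\la l+k\ra^2}\lesssim\Bigl(\sum_l\frac{(1-c_l)^2}{\la l\ra^4}\Bigr)^{1/2},
\]
by the Cauchy-Schwarz inequality. This is $O(\lambda^{1/40})$ for $c_l=\mathbf 1_{|l|\le\Lambda}$. It is $O(\lambda^{1/4})$ for $c_l=b_l$, since $1-b_l\le\min(1,\lambda\la l\ra^2)$. By hypercontractivity the corresponding $L^q$-norms are $O(q\lambda^{1/80})$ and $O(q\lambda^{1/8})$, uniformly in $k$ and $q\ge2$.

Given $\phi$, Bernstein's inequality bounds the $L^q$-norm of each Fourier coefficient of $\lambda\sum\delta_{x_j}-|\psi|^2$ by $C(\sqrt{q\lambda}\,\|\psi\|_2+q\lambda)$. Since $\E\|\psi\|_2^2\lesssim\lambda^{-1/2}$, the unconditional norm is $O(q\lambda^{1/4})$.

We also have $\sum_k\hat v(\ve k)\lesssim\ve^{-3}$, $|\theta_\ve|\lesssim\ve^{-1}$ and $\|\hat\sigma(k)\|_{L^q}\lesssim q$. By the inequalities of Minkowski and H\"older,
\[
\|\cW-\tilde V\|_{L^q}+\|V-\tilde V\|_{L^q}\lesssim q^2\ve^{-3}\lambda^{1/80},\qquad\|\Upsilon\|_{L^q}\lesssim q\lambda^{1/8}.
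\]
Now apply Markov's inequality with $q=\lambda^{-3\eta}$.
\end{proof}

The variables $V,\tilde V,\cW$ are non-negative, and $Z\ge\exp(-C\lambda^{-2\eta})$ by \eqref{nelson}. So, by the Cauchy-Schwarz inequality, $\mathcal B$ contributes $o(\lambda^2Z)$ to each weighted expectation below.

\begin{lemma}\label{lem.llt}
For non-negative $F\in\mathcal P$,
\[
(\lambda Z)^{-1}\E[F(\phi)e^{-\tilde V}\mathbf 1_{\{\cN=N\}}]\to p^F(m).
\]
The same holds with $\cW$ in place of $\tilde V$. If $F$ is a polynomial, $F(\phi)$ may be replaced by $F(\psi)$.
\end{lemma}

\begin{proof}
Let $n_k=(e^{\lambda\la k\ra^2}-1)^{-1}$. Integrating over the modes $\Lambda<|k|\le2\Lambda$ gives, for $|\xi|\le\pi/\lambda$,
\[
|\E[e^{i\xi\lambda\cN}|\mathcal G]|\le\prod_{\Lambda<|k|\le2\Lambda}|1+n_k(1-e^{i\lambda\xi})|^{-1}\le(1+c\xi^2\Lambda^{-4})^{-c\Lambda^3}.
\]
The last bound also holds for $|\E[e^{i\xi M}|\mathcal G]|$, for all real $\xi$. Its integral over $|\xi|>\Lambda$ is $O(e^{-c\Lambda})$. The conditional characteristic functions of $\lambda(\cN-\bar N_\lambda)$ and $M$ differ by at most $|\xi|\,\E[|\Upsilon|\,|\mathcal G]$.

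Let $\mathcal I$ be the interval of length $\lambda$ centered at $\lambda(N-\bar N_\lambda)$. Fourier inversion gives
\[
\lambda^{-1}|\PP(\cN=N|\mathcal G)-\PP(M\in\mathcal I|\mathcal G)|\lesssim\Lambda^2\bigl(\E[|\Upsilon|\,|\mathcal G]+\lambda\bigr)+e^{-c\Lambda}.
\]
For small $\lambda$ the function $Fe^{-\tilde V}/Z$ is $\mathcal G$-measurable. Multiply by it and take expectations. By Lemma \ref{lem.couple} and \eqref{moments}, the right side contributes $O(\lambda^{0.02})$. By Lemma \ref{lem.couple} and Theorem \ref{thm.cond} (3),
\[
(\lambda Z)^{-1}\E[Fe^{-\tilde V}\mathbf 1_{\{M\in\mathcal I\}}]=\lambda^{-1}\int_{\mathcal I}p_\ve^F+o(1)\to p^F(m).
\]
The statement for $\cW$ follows from Lemma \ref{lem.couple}. For the last statement, note that $|F(\psi)-F(\phi)|$ is at most $\lambda$ times a fixed non-negative polynomial.
\end{proof}

\subsection{Upper bound for the partition function and the moments}

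Let $a_0=a(e_0)$ and $O_k=a_0^k(a_0^*)^k$ for $k\ge0$. By the Feynman-Kac formula and Jensen's inequality in the time variable, the kernel of $e^{-\mathbb H-\cW}$ is non-negative and at most that of
\[
\int_0^1e^{-s\mathbb H}e^{-\cW}e^{-(1-s)\mathbb H}ds .
\]
The operator $O_k$ preserves positivity of functions and commutes with $\mathbb H$. Hence
\[
\Tr_N[O_ke^{-\mathbb H-\cW}]\le\Tr_N[e^{-\cW}e^{-\mathbb H}O_k]=e^{\lambda k}\Tr_N[e^{-\cW}a_0^ke^{-\mathbb H}(a_0^*)^k].
\]
Coherent vectors are eigenvectors of $a_0$, so the Glauber-Sudarshan formula gives
\begin{equation}\label{upper}
\lambda^kz_N\Tr[\Gamma_NO_k]\le e^{\lambda k}\,\E\bigl[|\hat\psi(0)|^{2k}e^{-\cW}\mathbf 1_{\{\cN=N\}}\bigr].
\end{equation}

\subsection{Approximation of the state}

Set
\[
\tilde z=\E[e^{-\tilde V}\mathbf 1_{\{\cN=N\}}],\qquad D=\tilde z^{-1}e^{-\tilde V}\mathbf 1_{\{\cN=N\}},\qquad\tilde\Gamma=\E[D\Pi].
\]
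By Lemma \ref{lem.llt}, $\tilde z/(\lambda Z)\to p(m)$, which is positive by Theorem \ref{thm.cond} (4).

We have $\Tr[\Pi\cW]=\E[\cW|\phi,\cN]$, and $\cW$ is bounded on the $N$-particle sector. So \eqref{mono} gives
\[
0\le\mathcal H(\tilde\Gamma|\Gamma_N)=\mathcal H(\tilde\Gamma|\Gamma^0)+\Tr[\tilde\Gamma\cW]+\log z_N\le\E[D(\cW-\tilde V)]+\log\frac{z_N}{\tilde z}.
\]
The expectation on the right tends to $0$ by Lemma \ref{lem.couple}. By \eqref{upper} with $k=0$ and Lemma \ref{lem.llt}, $\limsup z_N/\tilde z\le1$. With Pinsker's inequality we conclude that
\begin{equation}\label{close}
\frac{z_N}{\lambda Z}\to p(m),\qquad\|\Gamma_N-\tilde\Gamma\|_1\to0 .
\end{equation}

Now we prove (1). The explicit form of the Poisson weights and Lemma \ref{lem.llt}, applied to $N-k$, give
\[
\lambda^k\Tr[\tilde\Gamma a^*(f)^ka(f)^k]=\tilde z^{-1}\E\bigl[|\la f,\psi\ra|^{2k}e^{-\tilde V}\mathbf 1_{\{\cN=N-k\}}\bigr]\to\int|\la f,\phi\ra|^{2k}d\nu_m .
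\]
Since $\Gamma_N$ has a non-negative kernel and $(a_0^*)^ka_0^k\le O_k$,
\[
\lambda^k\Tr[\Gamma_Na^*(f)^ka(f)^k]\le\bigl((2\pi)^3\|f\|_\infty^2\bigr)^k\lambda^k\Tr[\Gamma_NO_k].
\]
The right side is bounded, by \eqref{upper}, \eqref{close} and Lemma \ref{lem.llt}. Thus the observable $\lambda a^*(f)a(f)$ has bounded moments of all orders in both states. By \eqref{close}, the total variation distance between its two distributions tends to $0$. Finally, $\lambda^ka^*(f)^ka(f)^k$ is a polynomial of degree $k$ in this observable, with bounded coefficients. This proves (1).

For (2), summing \eqref{upper} with $k=0$ gives $\sum_{N'}z_{N'}\le\E[e^{-\cW}]=(1+o(1))Z$. Since \eqref{close} holds for every $m$, Fatou's lemma gives $\liminf Z^{-1}\sum_{N'}z_{N'}\ge\int p=1$. Hence $\sum_{N'}z_{N'}\sim Z$, and (2) follows from \eqref{close}. \qed

\begin{thebibliography}{99}
\bibitem{bg} Barashkov, N.; Gubinelli, M.; The $\Phi^4_3$ measure via Girsanov's theorem. Electron. J. Probab. 26 (2021).

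\bibitem{be} Benfatto, G.; Cassandro, M.; Gallavotti, G.; Nicol\`o, F.; Olivieri, E.; Presutti, E.; Scacciatelli, E.; Ultraviolet stability in Euclidean scalar field theories. Comm. Math. Phys. 71 (1980), 95--130.

\bibitem{bo} Bogachev, V. I.; {\it Gaussian measures.} American Mathematical Society, 1998.

\bibitem{dnr} Deuchert, A.; Napi\'orkowski, M.; Ruba, B.; Random field approximation and local counting statistics for the weakly interacting thermal Bose gas. arXiv:2609.12804.

\bibitem{dr} Dinh, V. D.; Rougerie, N.; From bosonic canonical ensembles to non-linear Gibbs measures. arXiv:2412.13597.

\bibitem{dgr} Duch, P.; Gubinelli, M.; Rinaldi, P.; Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. arXiv:2303.18112.

\bibitem{foc} Focusing Hartree Gibbs measures from grand-canonical Bose gases in two and three dimensions. Preprint, arXiv:2612.24610.

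\bibitem{fgr} Friz, P.; Gatheral, J.; Radoi\v ci\'c, R.; Forests, cumulants, martingales. Ann. Probab. 50 (2022), 1418--1445.

\bibitem{fkss} Fr\"ohlich, J.; Knowles, A.; Schlein, B.; Sohinger, V.; The mean-field limit of quantum Bose gases at positive temperature. J. Amer. Math. Soc. 35 (2022), 955--1030.

\bibitem{fkss2} Fr\"ohlich, J.; Knowles, A.; Schlein, B.; Sohinger, V.; The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas. arXiv:2201.07632.

\bibitem{gm} Gubinelli, M.; Meyer, S.-J.; The FBSDE approach to sine-Gordon up to $6\pi$. arXiv:2401.13648.

\bibitem{ja} Janson, S.; {\it Gaussian Hilbert spaces.} Cambridge University Press, 1997.

\bibitem{lrv} Lacoin, H.; Rhodes, R.; Vargas, V.; A probabilistic approach of ultraviolet renormalization in the boundary sine-Gordon model. Probab. Theory Related Fields 185 (2023), 1--40.

\bibitem{lnr} Lewin, M.; Nam, P. T.; Rougerie, N.; Classical field theory limit of many-body quantum Gibbs states in 2D and 3D. Invent. Math. 224 (2021), 315--444.

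\bibitem{li} Liang, H.; An upper-symbol approach to $\Phi^4_d$ limits of Bose gases. arXiv:2609.26518.

\bibitem{mw} Moinat, A.; Weber, H.; Space-time localisation for the dynamic $\Phi^4_3$ model. Comm. Pure Appl. Math. 73 (2020), 2519--2555.

\bibitem{nzz} Nam, P. T.; Zhu, R.; Zhu, X.; $\Phi^4_3$ theory from many-body quantum Gibbs states. arXiv:2502.04884.

\bibitem{oq} Oh, T.; Quastel, J.; On invariant Gibbs measures conditioned on mass and momentum. J. Math. Soc. Japan 65 (2013), 13--35.

\bibitem{op} Ohya, M.; Petz, D.; {\it Quantum entropy and its use.} Springer, 1993.

\bibitem{po} Polchinski, J.; Renormalization and effective Lagrangians. Nuclear Phys. B 231 (1984), 269--295.

\bibitem{vo} Vogel, Q.; Fluctuations for the critical free Bose gas. arXiv:2605.09180.
\end{thebibliography}
\end{document}
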